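\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{maintheo}{Theorem}
\renewcommand{\themaintheo}{\Alph{maintheo}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cay}{\widetilde{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\Cancel}{Cancel}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Ear}{Ear}
\DeclareMathOperator{\dist}{dist}

\title[Sharp thresholds for Property (T)]{Sharp thresholds for Property (T) in the square and $k$-gonal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study random groups in the $k$-gonal model, where the relators have a fixed length $k$ and the number of generators tends to infinity. For every $k\geq 3$ with $k\not\equiv 1 \pmod 4$ we prove that Kazhdan's Property (T) has a sharp density threshold, equal to $(\lfloor k/2\rfloor+1)/2k$. In particular, the threshold in the square model is $\frac38$. The threshold was previously known only for $k=3$ and $k=6$. For $k\equiv 1\pmod 4$ we confine the transition to an interval of length $\frac{3}{10k}$. Above the threshold we average a harmonic cocycle over groups of relators with a common prefix. Below it we construct walls by an induction along a partial order on the 2-cells of the Cayley complex.
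\end{abstract}

\maketitle

\section{Introduction}

In \cite{Odr25} Odrzyg\'o\'zd\'z showed that Property (T) appears in the hexagonal model of random groups exactly at density $\frac13$, and that it fails in the square model at densities $<\frac38$. Recently Orlef and Odrzyg\'o\'zd\'z \cite{OO26} established Property (T) in the square model at densities $>\frac5{12}$. We close this gap, and we treat relators of all other lengths at the same time. The general model is due to Ashcroft and Roney-Dougal \cite{ARD20}.

\begin{defi}[$k$-gonal model]
Fix $k\geq3$ and a \emph{density} $d\in(0,1)$. Let $S$ be a set of $n$ generators, let $A=S\sqcup S^{-1}$, and let $W\subset A^k$ consist of the cyclically reduced words of length $k$. A \emph{random group in the $k$-gonal model at density $d$} is $G=\langle S\mid R\rangle$, where $R$ is a uniformly random subset of $W$ of size $\lfloor(2n-1)^{kd}\rfloor$. The cases $k=3,4,6$ are the \emph{triangular}, \emph{square} and \emph{hexagonal} models.

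An event holds \emph{with overwhelming probability} (w.o.p.) if its probability tends to $1$ as $n\to\infty$. A number $d_0$ is the \emph{sharp threshold} for Property (T) if $G$ w.o.p.\ has (T) at each density $>d_0$ and w.o.p.\ fails to have it at each density $<d_0$.
\end{defi}

Besides the hexagonal model, the threshold has been determined only for the triangular model, where it is also $\frac13$ \cite{Zuk03,KK13}. For longer relators, Montee \cite{Mon22} proved Property (T) at densities $>\frac13$ when $3$ divides $k$, and Ashcroft \cite{Ash23} proved it at densities $>\lceil k/3\rceil/k$ for $k\geq 8$. In the other direction, \cite[Theorem D]{Ash22} gives the failure of (T) at densities $<\lfloor k/2\rfloor/2k$.

Throughout the paper we put
$$d_k:=\frac{\lfloor k/2\rfloor+1}{2k}=
\begin{cases}\frac14+\frac1{2k}&\text{for even }k,\\[2pt] \frac14+\frac1{4k}&\text{for odd }k.\end{cases}$$
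Our main result reads as follows.

\begin{maintheo}\label{thm:A}
Let $k\geq3$ and $k\not\equiv1\pmod4$. Then $d_k$ is the sharp threshold for Property \emph{(T)} in the $k$-gonal model. In particular, the sharp threshold in the square model is $\frac38$.
\end{maintheo}

In the remaining residue class we do not obtain matching bounds.

\begin{maintheo}\label{thm:B}
Let $k\geq5$ and $k\equiv1\pmod4$. A random group in the $k$-gonal model w.o.p.\ does not have Property \emph{(T)} at densities $<\frac14+\frac1{4k}$, and w.o.p.\ has Property \emph{(T)} at densities $>\frac14+\frac{11}{20k}$.
\end{maintheo}

For example, the threshold for $k=7$ is $\frac27$, and for $k=5$ the transition takes place in $[\frac3{10},\frac9{25}]$. Table \ref{table} compares further cases with the bounds quoted above.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|cccccc}
$k$ & 4 & 8 & 9 & 10 & 11 & 12\\ \hline
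earlier bounds & $[\frac38,\frac5{12}]$ & $[\frac14,\frac38]$ & $[\frac29,\frac13]$ & $[\frac14,\frac25]$ & $[\frac5{22},\frac4{11}]$ & $[\frac14,\frac13]$\\
this paper & $\frac38$ & $\frac5{16}$ & $[\frac5{18},\frac{14}{45}]$ & $\frac3{10}$ & $\frac3{11}$ & $\frac7{24}$
\end{tabular}
\medskip
\caption{Location of the threshold for Property (T).}\label{table}
\end{table}

Property (T) is proved in Section \ref{sec:T}. The starting point is the mechanism by which Oppenheim \cite{Opp26} obtained (T) at densities $>\frac14$ in the Gromov model: one plays a harmonic cocycle against the expansion of graphs whose vertices are words of about a quarter of the relator length. For fixed $k$ this mechanism, applied to one relator at a time, reaches $d_k$ when $k\equiv2,3\pmod4$. To handle the other lengths we apply it to several relators with a common prefix, and derive a contradiction from Bessel's inequality. Configurations of several 2-cells also appear in \cite{OO26}, where three squares around a vertex yield a triangular relation to which a spectral criterion is applied. In the square model we use instead two squares with two common edges.

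The failure of (T) at densities $<d_k$ is proved, for all $k\geq 3$, in Section \ref{sec:notT}, on the basis of Sections \ref{sec:iso}, \ref{sec:ears} and \ref{sec:walls}. We use walls in the Cayley complex, following Ollivier and Wise \cite{OW11}. Their walls cross each 2-cell through antipodal points, and have to be corrected at higher densities. Such corrections were designed by Mackay and Przytycki \cite{MP15} and Montee \cite{Mon23} for the Gromov model, and by Odrzyg\'o\'zd\'z \cite{Odr25} for $k=4,6$. From \cite{Odr25} we take the idea of ordering the 2-cells to which a wall returns by means of their \emph{ears}. Our ears, however, are defined by counting edges, before any wall has been drawn. This lets us build the walls by induction, in the same way for every $k$. The results of \cite{Ash22} are not used.

One reason to study $k$-gonal models is that they should approximate the Gromov model. Montee \cite[Conjecture 1.2]{Mon22} conjectured that their thresholds converge, as $k\to\infty$, to the threshold of the Gromov model, which is $\frac14$ according to \cite{Ash22,Opp26}. Theorems \ref{thm:A} and \ref{thm:B} show that for every $k$ the transition occurs within $\frac{11}{20k}$ of $\frac14$. This gives the conjectured limit, although for $k\equiv1\pmod4$ we do not prove that the transition is sharp.

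\section{Isoperimetric inequalities}\label{sec:iso}

From now on
$$\alpha:=kd,\qquad m:=\lfloor k/2\rfloor,$$
so that $d<d_k$ means $2\alpha<m+1$. Let $\cay$ be the Cayley complex of $G=\langle S\mid R\rangle$, that is, the universal cover of the presentation complex. Its vertices, edges and 2-cells are indexed by $G$, $G\times S$ and $G\times R$, and $G$ acts freely on each of these sets. We write $\dist$ for the path metric on $\cay^{(1)}$ in which edges have length $1$.

We single out one generator $s\in S$, independently of $R$.

\begin{defi}
Let $Y$ be a finite set of 2-cells of $\cay$. The \emph{degree} $\deg_Y(e)$ of an edge $e$ is the number of times the boundary paths of the cells of $Y$ traverse $e$. We put
$$\Cancel(Y):=\sum_{e:\ \deg_Y(e)\geq1}(\deg_Y(e)-1),$$
and we let $\Fix(Y)$ be the number of edges of positive degree labelled by $s$.
\end{defi}

The next lemma is a variant of the local non-planar inequality of \cite[Section~2]{Odr25}, with fixed edges as in \cite{Odr16}. The proof is the usual counting argument for diagrams in random groups.

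\begin{lemma}\label{lem:local}
For every fixed $K$, w.o.p.\ every set $Y$ of at most $K$ two-cells of $\cay$ satisfies
\begin{equation}\label{eq:local}
\Cancel(Y)+\Fix(Y)\leq\alpha|Y|.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $Y$ violates \eqref{eq:local}. Let $w_1,\dots,w_q$ be the distinct relators of the cells of $Y$, where $w_i$ is used by $\mu_i$ cells and $\mu_1\geq\dots\geq\mu_q$. A traversal of an edge by a cell of $Y$ has \emph{type} $(i,p)$ if it corresponds to the $p$-th letter of $w_i$. An edge and a type determine the cell, so different traversals of one edge have different types. Order the types lexicographically. Call a traversal \emph{forced} if its edge is labelled by $s$ or has a traversal of smaller type. There are exactly $\Cancel(Y)+\Fix(Y)$ forced traversals.

Let $P_i$ be the set of those $p$ for which some traversal of type $(i,p)$ is forced. With $\mu_{q+1}=0$ we have
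$$0<\sum_{i=1}^q\mu_i(|P_i|-\alpha)=\sum_{t=1}^q(\mu_t-\mu_{t+1})\sum_{i\leq t}(|P_i|-\alpha).$$
Hence $\kappa:=\sum_{i\leq t}|P_i|>\alpha t$ for some $t\leq K$. The words $w_1,\dots,w_t$ satisfy a system of $\kappa$ equations, one for each $(i,p)$ with $i\leq t$ and $p\in P_i$. That equation expresses the $p$-th letter of $w_i$ as $s^{\pm1}$, or as a letter of a specified smaller type, or as the inverse of such a letter.

The number of such systems is bounded in terms of $k$ and $K$. Each has at most $(2n)^{kt-\kappa}$ solutions. Any $t$ given distinct words lie in $R$ with probability at most $(|R|/|W|)^t=O(n^{(\alpha-k)t})$. So the probability that distinct relators solve a given system is $O(n^{\alpha t-\kappa})$, which tends to $0$.
\end{proof}

We also need Ollivier's planar inequality \cite{Oll07} in its form for the $k$-gonal model.

\begin{theorem}[{\cite[Section 2]{Odr25}, see also \cite{ARD20}}]\label{thm:planar}
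If $d<\frac12$ and $\eps>0$, then w.o.p.\ every reduced van Kampen diagram $D$ satisfies $|\partial D|\geq k(1-2d-\eps)|D|$, where $|D|$ is the number of 2-cells of $D$.
\end{theorem}

\begin{cor}\label{cor:geometry}
If $d<d_k$, then w.o.p.\ the following hold.
\begin{enumerate}
\item Every closed edge-path of length $\ell$ in $\cay$ is, as a chain modulo $2$, the boundary of a set of at most $\ell$ two-cells.
\item The graph $\cay^{(1)}$ is $\delta$-hyperbolic, where $\delta$ depends only on $k$.
\item The boundary path of every 2-cell is an embedded cycle.
\end{enumerate}
\end{cor}

\begin{proof}
We have $k(1-2d)>k-m-1\geq1$. So w.o.p.\ $|\partial D|>(k-m-1)|D|\geq|D|$ for all reduced diagrams with at least one 2-cell. This gives (1). It also gives (2), because a linear isoperimetric inequality implies hyperbolicity with a constant that depends only on the isoperimetric constant and the length of the relators (see the proof of \cite[Theorem III.H.2.9]{BH99}).

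The label of an embedded cycle in $\cay^{(1)}$ is a nonempty cyclically reduced word. If its area is $1$, then its length is $k$. Otherwise its length exceeds $2(k-m-1)\geq k/2$. A boundary path visiting some vertex twice would contain an embedded cycle of length at most $k/2$, and (3) follows.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

We recall three standard tools. A \emph{cocycle} for an orthogonal representation $\pi$ of $G$ on a real Hilbert space $\mathcal H$ is a map $b\colon G\to\mathcal H$ with $b(gh)=b(g)+\pi(g)b(h)$. We evaluate $b$ and $\pi$ on words through their images in $G$.

\begin{theorem}[Shalom \cite{Sha00}]\label{thm:harmonic}
If $G=\langle S\mid R\rangle$ does not have Property \emph{(T)}, then some orthogonal representation of $G$ has a cocycle $b\neq0$ which is \emph{harmonic}, that is, $\sum_{a\in A}b(a)=0$.
\end{theorem}

The usual formulation \cite[Theorem 3.2.1]{BHV08} is that for some $\pi$ the coboundaries $g\mapsto\pi(g)v-v$ are not dense among the cocycles. The cocycles form a Hilbert space with squared norm $\sum_{a\in A}\|b(a)\|^2$. A cocycle orthogonal to all coboundaries is harmonic, since $\sum_a\langle b(a),\pi(a)v-v\rangle=-2\langle\sum_ab(a),v\rangle$.

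For a matrix, $\|\cdot\|$ denotes the operator norm.

\begin{theorem}[{matrix Bernstein inequality, \cite[Theorem 1.6]{Tro12}}]\label{thm:bernstein}
Let $Z_i$ be finitely many independent random real $n_1\times n_2$ matrices with $\EE Z_i=0$ and $\|Z_i\|\leq\rho$. Suppose that $\|\sum\EE Z_iZ_i^T\|$ and $\|\sum\EE Z_i^TZ_i\|$ are at most $v$. Then for every $\tau>0$
$$\mathbb P\Big(\Big\|\sum Z_i\Big\|\geq\tau\Big)\leq(n_1+n_2)\exp\Big(-\frac{\tau^2/2}{v+\rho\tau/3}\Big).$$
\end{theorem}

The last tool combines the local-to-global principle for quasi-geodesics with their stability.

\begin{theorem}[{\cite[Chapitre 3]{CDP90}}]\label{thm:quasi}
For all $\delta\geq0$ and $\lambda\geq1$ there are $L_0,\lambda',\Delta\geq1$ with the following property. Let $x_0,\dots,x_t$ be points of a $\delta$-hyperbolic geodesic space such that $\dist(x_{i-1},x_i)\leq\lambda$ for all $i$, and
$$|i-i'|\leq\lambda(\dist(x_i,x_{i'})+1)\quad\text{whenever }|i-i'|\leq L_0.$$
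Then $t\leq\lambda'(\dist(x_0,x_t)+1)$, and $\{x_0,\dots,x_t\}$ is at Hausdorff distance at most $\Delta$ from every geodesic between $x_0$ and $x_t$.
\end{theorem}

\section{Property (T) in the $k$-gonal model}\label{sec:T}

In this section we put $j:=\lfloor(k+2)/4\rfloor$ and
$$r:=\begin{cases}1&\text{if }k=4j-2\text{ or }k=4j-1,\\ 2&\text{if }k=4j,\\ 5&\text{if }k=4j+1.\end{cases}$$
We also write $N:=|A|=2n$. Our aim is the following.

\begin{prop}\label{prop:T}
If $kd>j+1-\frac1r$, then a random group in the $k$-gonal model at density $d$ w.o.p.\ has Property \emph{(T)}.
\end{prop}

We first describe informally where $\frac38$ comes from in the square model. There are about $n^{8d-2}$ pairs of relators with the same first two letters. Each pair maps a copy of the graph $K_{2,3}$ to the Cayley graph. For $d>\frac38$ there are many more such pairs than generators. This forces a harmonic cocycle to send adjacent edges of $K_{2,3}$ to vectors that are, on average, orthogonal and of equal length. But no Euclidean configuration has this shape, because three vertices of a square determine the fourth.

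\subsection{Books}

\begin{defi}[book]
The \emph{book} $\Gamma$ is the oriented graph formed by a path $e_1\cdots e_{j+1}$, called the \emph{spine}, and $r$ further paths $e^l_{j+2}\cdots e^l_k$, $1\leq l\leq r$. These lead from the end of the spine to its beginning and are otherwise disjoint from it and from each other. The $r$ cycles $e_1\cdots e_{j+1}e^l_{j+2}\cdots e^l_k$ are the \emph{pages}. Two distinct edges are \emph{close} if they are the first and the last edge of an embedded path with at most $2j$ edges. Such a path need not respect the orientation.
\end{defi}

\begin{lemma}\label{lem:book}
There is $\eps_0=\eps_0(k)\in(0,1)$ such that no real Hilbert space contains vectors $V_e$, indexed by the edges of $\Gamma$, with the following properties:
\begin{enumerate}
\item the vectors of each page sum to zero;
\item $\big|\|V_e\|^2-1\big|\leq\eps_0$ for every $e$;
\item $|\langle V_e,V_{e'}\rangle|\leq\eps_0$ whenever $e$ and $e'$ are close.
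\end{enumerate}
\end{lemma}

\begin{proof}
These are closed conditions on the Gram matrix, which is bounded and of fixed size. By compactness it suffices to rule out $\eps_0=0$. Let $V_1,\dots,V_k$ be the unit vectors of one page, indexed modulo $k$. Any two of them at cyclic distance between $1$ and $2j-1$ are orthogonal. If $k\leq4j-1$, they are therefore orthonormal, which contradicts (1).

Now let $k\geq 4j$, put $c_i=\langle V_i,V_{i+2j}\rangle$, and take the inner product of (1) with $V_i$. For $k=4j$ we get $c_i=-1$. For $k=4j+1$ we get $1+c_i+c_{i-2j}=0$. In this case $c_i+\frac12$ changes sign when $i$ is shifted by $2j$, and $k$ such shifts return to $i$. As $k$ is odd, $c_i=-\frac12$.

The edge $e^l_{2j+1}$ is the $j$-th edge after the end of the spine. So the edges $e^1_{2j+1},\dots,e^r_{2j+1}$ are pairwise close, and their vectors are orthonormal. Bessel's inequality for the unit vector $V_{e_1}$ now reads $2\cdot1\leq1$ if $k=4j$, and $5\cdot\frac14\leq1$ if $k=4j+1$. Both are false.
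\end{proof}

A \emph{labelling} is a map $\omega$ from the edges of $\Gamma$ to $A$. Under a labelling every path reads a word, where an edge traversed backwards contributes the inverse of its letter.

\begin{defi}\label{def:uniform}
Let $B,\eps>0$. A set $\Omega$ of labellings is \emph{$(B,\eps)$-uniform} if it satisfies two conditions.
\begin{enumerate}
\item[(U1)] For each edge $e$ and each $a\in A$, the number of $\omega\in\Omega$ with $\omega(e)=a$ differs from $B/N$ by at most $\eps B/N$.
\item[(U2)] Let $\gamma$ be an embedded path in $\Gamma$ with $t$ edges, $2\leq t\leq2j$, and put $t_1=\lceil t/2\rceil$, $t_2=\lfloor t/2\rfloor$. Let $M_\gamma$ be the $A^{t_1}\times A^{t_2}$ matrix whose $(u,u')$ entry counts the $\omega\in\Omega$ under which $\gamma$ reads $uu'$. Then
$$\|M_\gamma-BN^{-t}\mathbf J\|\leq\eps BN^{-t/2},$$
where $\mathbf J$ is the matrix with all entries equal to $1$.
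\end{enumerate}
\end{defi}

\begin{lemma}\label{lem:criterion}
Suppose that for some $B>0$ there is a $(B,\eps_0)$-uniform set $\Omega$ of labellings under which all pages read elements of $R$. Then $G=\langle S\mid R\rangle$ has Property \emph{(T)}.
\end{lemma}

\begin{proof}
Otherwise Theorem \ref{thm:harmonic} gives a harmonic cocycle $b\colon G\to\mathcal H$, which we scale so that $\sum_{a\in A}\|b(a)\|^2=N$. The pages generate $\pi_1(\Gamma)$, so each $\omega\in\Omega$ defines a label-preserving map $\Gamma\to\cay^{(1)}$ that sends the beginning of the spine to $1$. If this map sends the initial and terminal vertices of $e$ to $g$ and $g'$, put
$$v_e(\omega):=b(g')-b(g)=\pi(g)b(\omega(e)).$$
We claim that the vectors $V_e:=B^{-1/2}(v_e(\omega))_{\omega\in\Omega}\in\mathcal H^\Omega$ have the three properties in Lemma \ref{lem:book}. The sum along a page telescopes, which gives (1). Property (2) follows from (U1).

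For (3), let $e,e'$ be the first and the last edge of a path $\gamma$ as in (U2). For $u=u_1\cdots u_{t_1}\in A^{t_1}$ and $u'=u'_1\cdots u'_{t_2}\in A^{t_2}$ put
$$\Phi(u):=\pi(u)^{-1}b(u_1),\qquad\Psi(u'):=\pi(u'_1\cdots u'_{t_2-1})b(u'_{t_2}).$$
If $\gamma$ reads $uu'$ under $\omega$, then $\langle v_e(\omega),v_{e'}(\omega)\rangle=\pm\langle\Phi(u),\Psi(u')\rangle$. The sign depends only on the directions in which $\gamma$ traverses $e$ and $e'$. Summing over the last letter of $u'$ and using harmonicity, we get $\sum_{u'}\Psi(u')=0$. Therefore
$$\pm\langle V_e,V_{e'}\rangle=\frac1B\sum_{u,u'}\big(M_\gamma(u,u')-BN^{-t}\big)\langle\Phi(u),\Psi(u')\rangle.$$
We have $\sum_u\|\Phi(u)\|^2=N^{t_1}$ and $\sum_{u'}\|\Psi(u')\|^2=N^{t_2}$. A matrix has the same norm on $\mathcal H$-valued functions as on scalar ones, so (U2) gives
$$|\langle V_e,V_{e'}\rangle|\leq B^{-1}\cdot\eps_0BN^{-t/2}\cdot N^{t/2}=\eps_0.$$
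This proves the claim and contradicts Lemma \ref{lem:book}.
\end{proof}

\subsection{Books in a random presentation}

\begin{proof}[Proof of Proposition \ref{prop:T}]
Choose $\beta$ with $j+1-\frac1r<\beta<\min(kd,j+1)$. Let $R'$ contain each word of $W$ independently with probability $p:=N^{\beta-k}$. Then $\EE|R'|\leq N^\beta=o(|R|)$, and $R'$ is uniform once its size is given. So $R'$ and $R$ can be coupled in such a way that w.o.p.\ $R'\subseteq R$. By Lemma \ref{lem:criterion} it is enough to find, w.o.p., a $(B,\eps_0)$-uniform set of labellings with pages in $R'$.

For each $\sigma\in A^{j+1}$ that is the prefix of exactly $r$ words of $R'$, write these words on the pages in a uniformly random order. Let $\Omega$ be the set of labellings obtained in this way. The outcomes for different $\sigma$ are independent.

The book has $\nu=j+1+r(k-j-1)$ edges. Put
$$q:=\frac{p^r}{r!},\qquad B:=qN^\nu=\frac{N^{j+\theta}}{r!},\qquad\text{where }\theta:=1-r(j+1-\beta)>0.$$
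Call a labelling \emph{admissible} if its pages read $r$ distinct elements of $W$. All but a fraction $O(1/N)$ of the $N^\nu$ labellings are admissible, and only admissible ones can lie in $\Omega$. An admissible labelling with spine $\sigma$ lies in $\Omega$ with probability $q(1-p)^{n_\sigma-r}$, where $n_\sigma\leq N^{k-j-1}$ counts the words of $W$ with prefix $\sigma$. Here $pn_\sigma\leq N^{\beta-j-1}\to0$. We conclude that
\begin{equation}\label{eq:mean}
\mathbb P(\omega\in\Omega)\leq q\ \text{ for every labelling }\omega,\qquad\EE|\Omega|=(1-o(1))B.
\end{equation}

\textbf{Condition (U1).} The distribution of $\Omega$ is invariant under the permutations of $A$ that commute with inversion, and these act transitively on $A$. So the number of $\omega\in\Omega$ with $\omega(e)=a$ has mean $\EE|\Omega|/N=(1-o(1))B/N$. It is a sum of independent indicators, one for each $\sigma$, and $B/N\geq N^\theta/r!$. Chernoff's inequality and a union bound over the $\nu N$ pairs $(e,a)$ show that (U1) holds w.o.p.\ with $\eps=\eps_0$.

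\textbf{Condition (U2).} Fix one of the boundedly many paths $\gamma$. Its edges are distinct, so it reads any given word under exactly $N^{\nu-t}$ labellings. By \eqref{eq:mean}, the entries of $BN^{-t}\mathbf J-\EE M_\gamma$ lie in $[0,BN^{-t}]$ and their sum is $o(B)$. The sum of their squares is thus $o(B^2N^{-t})$, and so
\begin{equation}\label{eq:bias}
\|BN^{-t}\mathbf J-\EE M_\gamma\|=o(BN^{-t/2}).
\end{equation}

Write $M_\gamma=\sum_\sigma U_\sigma$, where $U_\sigma$ is the contribution of the spine $\sigma$. The matrices $U_\sigma$ are independent, and each is zero or has a single nonzero entry, equal to $1$. Put $Z_\sigma=U_\sigma-\EE U_\sigma$, so that $\|Z_\sigma\|\leq2$. In the positive semidefinite order we have $\sum\EE Z_\sigma Z_\sigma^T\preceq\sum\EE U_\sigma U_\sigma^T$. The right-hand side is the diagonal matrix of the row sums of $\EE M_\gamma$, which are at most $BN^{-t_1}$. In the same way $\|\sum\EE Z_\sigma^TZ_\sigma\|\leq BN^{-t_2}$.

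Apply Theorem \ref{thm:bernstein} with $\rho=2$, $v=BN^{-t_2}$ and $\tau=\frac12\eps_0BN^{-t/2}\leq v$. Since $t_1\leq j$, we obtain
$$\mathbb P\big(\|M_\gamma-\EE M_\gamma\|\geq\tau\big)\leq2N^j\exp\Big(-\frac{\eps_0^2BN^{-t_1}}{16}\Big)\leq2N^j\exp\Big(-\frac{\eps_0^2N^\theta}{16\,r!}\Big)\longrightarrow0.$$
Together with \eqref{eq:bias} this shows that (U2) holds w.o.p.\ with $\eps=\eps_0$.
\end{proof}

\section{Ears of 2-cells}\label{sec:ears}

In Sections \ref{sec:ears}--\ref{sec:notT} we work at a density $d<d_k$. The relevance of this bound is as follows. A wall that crosses a 2-cell through antipodal points divides its boundary into two arcs, each meeting at least $m+1$ edges. If the wall closes up, then in each of its cells the edges along one of these arcs are shared with other cells. That amounts to a cancellation of at least $\frac{m+1}2=kd_k$ per cell, which Lemma \ref{lem:local} forbids.

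We fix all constants now. They depend only on $k$ and $d$. Put
$$C:=\frac1{m+1-2\alpha},\qquad\lambda:=5k(1+C),$$
and let $L_0,\lambda',\Delta$ be given by Theorem \ref{thm:quasi} for this $\lambda$ and the $\delta$ of Corollary \ref{cor:geometry}. Then put
\begin{gather*}
T:=\lfloor C(2\Delta+2)\rfloor+1,\qquad L:=kL_0+2\Delta+\lambda'(kT+2\Delta+1),\\
K:=(k+2+kC)L.
\end{gather*}
We assume that $G$ satisfies the conclusions of Corollary \ref{cor:geometry} and of Lemma \ref{lem:local} for this $K$. This holds w.o.p., and no further randomness will be used. In particular every 2-cell $c$ has $k$ distinct edges, whose set we denote by $\partial c$.

\begin{defi}
Let $Y$ be a finite set of 2-cells and $Q$ a finite set of edges of $\cay$. An edge is \emph{internal in $Y$} if it belongs to at least two cells of $Y$. We call $Y$ \emph{$Q$-saturated} if every cell of $Y$ has at least $m+1$ edges that are internal in $Y$ or lie in $Q$.
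\end{defi}

\begin{lemma}\label{lem:saturated}
Let $Y$ be $Q$-saturated with $|Y|\leq K$. Then $|Y|\leq C|Q'|$, where $Q'$ is the set of edges of $Q$ not labelled by $s$.
\end{lemma}

\begin{proof}
Count the pairs $(c,e)$ such that $c\in Y$, $e\in\partial c$, and $e$ is internal or lies in $Q$. There are at least $(m+1)|Y|$ of them. An internal edge $e$ occurs in $\deg_Y(e)\leq2(\deg_Y(e)-1)$ pairs. The other edges together occur in at most $\Fix(Y)+|Q'|$ pairs. By \eqref{eq:local},
\[(m+1)|Y|\leq2\Cancel(Y)+\Fix(Y)+|Q'|\leq2\alpha|Y|+|Q'|.\qedhere\]
\end{proof}

\begin{defi}[ear]
An \emph{ear} of a 2-cell $c$ is a $\partial c$-saturated set $Y$ of 2-cells with $c\notin Y$ and $|Y|\leq K$. The empty set is allowed.
\end{defi}

By Lemma \ref{lem:saturated} every ear has at most $kC$ cells. Since $2kC\leq K$, the union of two ears of $c$ is again an ear of $c$. Hence $c$ has an ear that contains all its other ears. We denote it by $\Ear(c)$. We have $|\Ear(c)|\leq kC$, and $\Ear(gc)=g\Ear(c)$ for $g\in G$.

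The following lemma says that ears define a strict partial order on the 2-cells. It plays the role of the order on crossings in \cite{Odr25}.

\begin{lemma}\label{lem:order}
If $c'\in\Ear(c)$, then $\Ear(c')\subseteq\Ear(c)\setminus\{c'\}$.
\end{lemma}

\begin{proof}
Let $Y=\Ear(c)\cup\Ear(c')$, so that $|Y|\leq K$. As $c'\in Y\setminus\Ear(c')$, an edge that a cell of $\Ear(c')$ shares with $c'$ is internal in $Y$. So every cell of $\Ear(c')$ has at least $m+1$ edges internal in $Y$. If $c\in\Ear(c')$, then by symmetry the same is true for the cells of $\Ear(c)$. Then $Y$ is nonempty and $\emptyset$-saturated, contrary to Lemma \ref{lem:saturated}. Thus $c\notin Y$, and $Y$ is an ear of $c$. Hence $\Ear(c')\subseteq\Ear(c)$, and $c'\notin\Ear(c')$ by definition.
\end{proof}

\section{Bent walls in the $k$-gonal model at density $<d_k$}\label{sec:walls}

Divide every edge of $\cay$ into three equal \emph{segments}, and call the two points of division \emph{marks}. Each 2-cell has $2k$ marks on its boundary. (Like the subdivision in \cite{OW11}, this serves to include odd $k$.) A \emph{chord} of a 2-cell is an abstract edge, attached to that cell, which joins two of its marks.

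\begin{defi}[bent hypergraph]\label{def:chords}
We choose the chords of each 2-cell $c$ by induction on $|\Ear(c)|$. By Lemma \ref{lem:order}, the chords of the cells of $\Ear(c)$ have already been chosen.
\begin{itemize}
\item Two marks of $c$ are \emph{linked} if they are equal or are connected by a path of chords of cells of $\Ear(c)$. This is an equivalence relation on the marks of $c$.
\item In each class of odd size we select one mark and call it \emph{active} in $c$. All other marks of $c$ are \emph{passive} in $c$.
\item The number of active marks is even, say $2h$. We number them cyclically along the boundary of $c$ and, for $1\leq i\leq h$, join the $i$-th to the $(i+h)$-th by a chord.
\end{itemize}
We make the selection for one cell in each $G$-orbit and translate it to the others. This is possible because $G$ acts freely on the 2-cells.

A \emph{bent hypergraph} is a connected component of the graph whose vertices are all marks of $\cay$ and whose edges are all chords. The group $G$ permutes the bent hypergraphs.
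\end{defi}

If $\Ear(c)$ is empty, the chords of $c$ join antipodal marks, as in \cite{OW11}. The next two lemmas show that two features of antipodal chords survive in general.

\begin{lemma}\label{lem:parity}
A bent hypergraph contains an even number of the marks of each 2-cell.
\end{lemma}

\begin{proof}
Each class of linked marks of $c$ lies in a single bent hypergraph and has an even number of passive members. The active marks are paired by the chords of $c$.
\end{proof}

\begin{lemma}\label{lem:long}
Let $I$ be either of the two closed arcs of the boundary of $c$ between the ends of a chord of $c$. Then at least $m+1$ edges of $c$ contain a segment of $I$ or belong to a cell of $\Ear(c)$.
\end{lemma}

\begin{proof}
The arc $I$ contains $h+1$ active marks, and the edge carrying such a mark contains a segment of $I$. Each of the $2k-2h$ passive marks is linked to another mark, so it lies on an edge of a cell of $\Ear(c)$. In total these are $2k-h+1\geq k+1$ marks. They occupy at least $\lceil(k+1)/2\rceil=m+1$ edges.
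\end{proof}

A path of chords is \emph{reduced} if any two consecutive chords in it are different. The goal of this section is the following theorem.

\begin{theorem}\label{thm:trees}
Let $x_0,\dots,x_t$ be the consecutive marks of a reduced path of chords. Then $t\leq\lambda'(\dist(x_0,x_t)+1)$, and $\{x_0,\dots,x_t\}$ is at Hausdorff distance at most $\Delta$ from every geodesic between $x_0$ and $x_t$. Moreover, every bent hypergraph is a tree.
\end{theorem}

We need two lemmas. The first one replaces the collared diagrams of \cite{OW11,Odr25} by chains modulo $2$. For a path $\eta$ in the subdivided graph $\cay^{(1)}$, let $Q(\eta)$ be the set of edges of $\cay$ in which $\eta$ traverses at least one segment. If $\eta$ is constant, then $Q(\eta)=\emptyset$. If $\eta$ is a geodesic of length $\rho$, then $|Q(\eta)|\leq\rho+2$.

\begin{lemma}\label{lem:closing}
Consider a path of $t\leq L$ chords from a mark $x$ to a mark $y$, whose chords belong to pairwise distinct cells $c_1,\dots,c_t$. Let $\eta$ be a path of length at most $L$ from $y$ to $x$ in the subdivided graph $\cay^{(1)}$. Then $c_1,\dots,c_t$ lie in a $Q(\eta)$-saturated set $Y$ with $|Y|\leq K$.
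\end{lemma}

\begin{proof}
Replace the chord of $c_i$ by a boundary arc $I_i$ of $c_i$ with the same ends. The arcs and $\eta$ form a closed path of length at most $(k+1)L$. Removing backtracks cyclically turns it into a closed edge-path of $\cay$, possibly empty, without changing its chain modulo $2$. By Corollary \ref{cor:geometry}(1) there is a set $F$ of at most $(k+1)L$ cells with
\begin{equation}\label{eq:chain}
\sum_{c\in F}\partial c+\sum_{i=1}^tI_i+\eta=0
\end{equation}
as chains of segments modulo $2$. If $c_i\in F$, we delete $c_i$ from $F$ and replace $I_i$ by the complementary arc $I_i+\partial c_i$. This preserves \eqref{eq:chain}. So we may assume that $F$ contains none of the $c_i$. Put
$$Y:=F\cup\{c_1,\dots,c_t\}\cup\Ear(c_1)\cup\dots\cup\Ear(c_t).$$
Then $|Y|\leq(k+1)L+L+kCL=K$.

The terms of \eqref{eq:chain} other than $\eta$ come from pairwise distinct cells of $Y$. A segment that occurs in one of them must occur in a second term. So the edge containing this segment is internal in $Y$ or lies in $Q(\eta)$. We can now check saturation for the three kinds of cells.
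\begin{itemize}
\item For a cell of $F$, the last observation applies to all $k$ of its edges.
\item For $c_i$, it applies to all edges containing a segment of $I_i$. The edges that $c_i$ shares with cells of $\Ear(c_i)$ are internal in $Y$ as well. By Lemma \ref{lem:long} this gives at least $m+1$ edges.
\item A cell of $\Ear(c_i)$ has at least $m+1$ edges that are internal in $\Ear(c_i)\cup\{c_i\}$, hence in $Y$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:noreturn}
The chords of a reduced path of at most $L$ chords belong to pairwise distinct 2-cells.
\end{lemma}

\begin{proof}
Suppose that the $i$-th and the $i'$-th chord belong to one cell $c$, where $i<i'$ and $i'-i$ is minimal among all such pairs. Different chords of $c$ have no common end, so $i'\geq i+2$. The chords strictly between these two form a nonempty path from a mark $x$ to a mark $y$, both active in $c$. By minimality their cells $c_1,\dots,c_t$ are pairwise distinct and different from $c$.

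If $x=y$, apply Lemma \ref{lem:closing} with a constant path $\eta$. It gives a nonempty $\emptyset$-saturated set of at most $K$ cells, which contradicts Lemma \ref{lem:saturated}.

If $x\neq y$, apply Lemma \ref{lem:closing} with $\eta$ a boundary arc of $c$. It gives a $\partial c$-saturated set $Y$ of at most $K$ cells that contains $c_1,\dots,c_t$. An edge that is internal in $Y$ but not in $Y\setminus\{c\}$ lies in $\partial c$. So $Y\setminus\{c\}$ is an ear of $c$, and $c_1,\dots,c_t\in\Ear(c)$. Thus $x$ and $y$ are linked. This is impossible, since a class contains at most one active mark.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trees}]
Consecutive marks of the path are at distance at most $k\leq\lambda$. Let $0<i'-i\leq L_0$, and let $\eta$ be a geodesic from $x_{i'}$ to $x_i$. Its length is at most $kL_0\leq L$. Lemmas \ref{lem:noreturn}, \ref{lem:closing} and \ref{lem:saturated} give
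$$i'-i\leq C|Q(\eta)|\leq C(\dist(x_i,x_{i'})+2)\leq\lambda(\dist(x_i,x_{i'})+1).$$
The first assertion now follows from Theorem \ref{thm:quasi}. If a bent hypergraph contained a cycle, we could run around it repeatedly and obtain arbitrarily long reduced paths with $x_0=x_t$. The first assertion excludes this.
\end{proof}

\section{Lack of Property (T) in the $k$-gonal model}\label{sec:notT}

By Lemma \ref{lem:parity} and the simple connectivity of $\cay$, a closed edge-path passes an even number of times through the marks of any bent hypergraph $\Lambda$. We say that $\Lambda$ \emph{separates} $g,g'\in G$ if some, and hence every, edge-path from $g$ to $g'$ passes an odd number of times through the marks of $\Lambda$. Let $\#(g,g')$ be the number of bent hypergraphs separating $g$ and $g'$. It is finite and invariant under left translations.

It remains to show that $\#$ is unbounded. For this we use the distinguished generator $s$.

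\begin{theorem}\label{thm:unbounded}
We have $\#(1,s^t)=2t$ for every $t\geq1$.
\end{theorem}

Consider the edge-path labelled by $s$ that runs through the vertices $s^i$, $i\in\mathbb Z$. We call it the \emph{line}. Let $(z_i)_{i\in\mathbb Z}$ be its consecutive marks, with $z_{2i}$ and $z_{2i+1}$ on the edge from $s^i$ to $s^{i+1}$.

\begin{lemma}\label{lem:line}
Every finite interval of the sequence $(z_i)$ satisfies the hypotheses of Theorem \ref{thm:quasi}. Moreover, the marks $z_i$ are pairwise distinct.
\end{lemma}

\begin{proof}
Note that if a set $F$ of 2-cells has its boundary modulo $2$ contained in a set of edges $Q$, then $F$ is $Q$-saturated.

Suppose first that $s$ has order $t\leq L$. The closed path reading $s^t$ has $t$ distinct edges. By Corollary \ref{cor:geometry}(1) it is the boundary of a set $F$ with $1\leq|F|\leq t$. All its edges are labelled by $s$, so Lemma \ref{lem:saturated} gives $F=\emptyset$, a contradiction.

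Thus for $t\leq L$ the part of the line from $1$ to $s^t$ has $t$ distinct edges. Close it up by a geodesic, of length $\rho\leq t$. The resulting path is the boundary of a set $F$ of at most $2L\leq K$ cells, and $|F|\leq C\rho$ by Lemma \ref{lem:saturated}. Each of the $t$ edges lies on the geodesic or in a cell of $F$. Hence $t\leq(1+kC)\dist(1,s^t)$. For $|i-i'|\leq L_0$ it follows that
$$|i-i'|\leq2(1+kC)(\dist(z_i,z_{i'})+2)+1\leq\lambda(\dist(z_i,z_{i'})+1).$$
Also $\dist(z_i,z_{i+1})\leq1$, so the hypotheses hold. By Theorem \ref{thm:quasi} the line is unbounded. So $s$ has infinite order and the $z_i$ are distinct.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unbounded}]
It is enough to show that the marks $z_i$ lie in pairwise different bent hypergraphs. Suppose that $z_a$ and $z_b$, with $a<b$, are joined by a reduced path of chords with marks $z_a=x_0,\dots,x_t=z_b$. Then $t\geq1$. By Theorem \ref{thm:trees}, Lemma \ref{lem:line} and Theorem \ref{thm:quasi}, both $\{x_0,\dots,x_t\}$ and $\{z_a,\dots,z_b\}$ are at Hausdorff distance at most $\Delta$ from a geodesic between $z_a$ and $z_b$.

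Put $t'=\min(t,T)$. Choose a mark $z_i$ and a geodesic $\xi$ of length at most $2\Delta$ from $x_{t'}$ to $z_i$. If $t'=t$, take $i=b$ and $\xi$ constant. We have $\dist(z_a,z_i)\leq kT+2\Delta$, and so $|i-a|\leq\lambda'(kT+2\Delta+1)$. Let $\eta$ be the path $\xi$ followed by the part of the line from $z_i$ to $z_a$. Its length is at most $L$, and also $t'\leq L$.

By Lemmas \ref{lem:noreturn} and \ref{lem:closing}, applied to the first $t'$ chords, there is a $Q(\eta)$-saturated set $Y$ with $t'\leq|Y|\leq K$. Every edge of $Q(\eta)\setminus Q(\xi)$ is labelled by $s$. Lemma \ref{lem:saturated} therefore gives $t'\leq C|Q(\xi)|$. If $t'=t$, this says that $t\leq0$. Otherwise it gives $T\leq C(2\Delta+2)$, contrary to the choice of $T$.
\end{proof}

\begin{cor}\label{cor:notT}
For every $k\geq3$ and $d<d_k$, a random group in the $k$-gonal model at density $d$ w.o.p.\ does not have Property \emph{(T)}.
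\end{cor}

\begin{proof}
Let $f(g)$ be the indicator function of the finite set of bent hypergraphs that separate $1$ and $g$. In the $\ell^2$ space over the set of all bent hypergraphs we have
$$\|f(g)-f(g')\|^2=\#(g,g')=\#(1,g^{-1}g').$$
So $g\mapsto\#(1,g)$ is a function conditionally of negative type. On a group with Property (T) all such functions are bounded \cite[Theorems 2.10.4 and 2.12.4]{BHV08}. This one is unbounded by Theorem \ref{thm:unbounded}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Corollary \ref{cor:notT} gives the failure of (T) in both theorems. Proposition \ref{prop:T} gives (T) when $kd>j+1-\frac1r$, and it remains to evaluate this bound. For $k=4j-2$ and $k=4j-1$ it is $j=kd_k$. For $k=4j$ it is $j+\frac12=kd_k$. For $k=4j+1$ it is $j+\frac45=\frac k4+\frac{11}{20}$.
\end{proof}

\begin{thebibliography}{ARD20}

\bibitem[ARD20]{ARD20} C.~J. Ashcroft and C.~M. Roney-Dougal, \emph{On random presentations with fixed relator length}, Comm. Algebra \textbf{48} (2020).

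\bibitem[Ash22]{Ash22} C.~J. Ashcroft, \emph{Random groups do not have Property (T) at densities below $1/4$}, arXiv:2206.14616.

\bibitem[Ash23]{Ash23} C.~J. Ashcroft, \emph{Property (T) in density-type models of random groups}, Groups Geom. Dyn. \textbf{17} (2023), 1325--1356.

\bibitem[BHV08]{BHV08} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem[BH99]{BH99} M.~R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CDP90]{CDP90} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[KK13]{KK13} M. Kotowski and M. Kotowski, \emph{Random groups and property (T): \.Zuk's theorem revisited}, J. Lond. Math. Soc. \textbf{88} (2013).

\bibitem[MP15]{MP15} J.~M. Mackay and P. Przytycki, \emph{Balanced walls for random groups}, Michigan Math. J. \textbf{64} (2015), 397--419.

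\bibitem[Mon22]{Mon22} M. Montee, \emph{Property (T) in $k$-gonal random groups}, Glasg. Math. J. \textbf{64} (2022); arXiv:2104.01621.

\bibitem[Mon23]{Mon23} M. Montee, \emph{Random groups at density $d<3/14$ act non-trivially on a CAT(0) cube complex}, Trans. Amer. Math. Soc. \textbf{376} (2023); arXiv:2106.14931.

\bibitem[Odr16]{Odr16} T. Odrzyg\'o\'zd\'z, \emph{The square model for random groups}, Colloq. Math. \textbf{142} (2016).

\bibitem[Odr25]{Odr25} T. Odrzyg\'o\'zd\'z, \emph{Bent walls for random groups in the square and hexagonal model}, Trans. Amer. Math. Soc. \textbf{378} (2025). Section numbers refer to arXiv:1906.05417.

\bibitem[Oll07]{Oll07} Y. Ollivier, \emph{Some small cancellation properties of random groups}, Internat. J. Algebra Comput. \textbf{17} (2007).

\bibitem[OW11]{OW11} Y. Ollivier and D.~T. Wise, \emph{Cubulating random groups at density less than $1/6$}, Trans. Amer. Math. Soc. \textbf{363} (2011).

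\bibitem[Opp26]{Opp26} I. Oppenheim, \emph{The property (T) threshold for random groups and Banach fixed point properties}, arXiv:2609.21255.

\bibitem[OO26]{OO26} D. Orlef and T. Odrzyg\'o\'zd\'z, \emph{Random groups in the square model have property (T) at densities over $\frac5{12}$}, arXiv:2609.24037.

\bibitem[Sha00]{Sha00} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000), 1--54.

\bibitem[Tro12]{Tro12} J.~A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem[\.Zuk03]{Zuk03} A. \.Zuk, \emph{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. \textbf{13} (2003), 643--670.

\end{thebibliography}

\end{document}
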